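\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Lg}{\mathfrak g}
\newcommand{\Lm}{\mathfrak m}
\newcommand{\Lt}{\mathfrak t}
\newcommand{\Lz}{\mathfrak z}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\hfill$\square$\medskip}

\begin{document}

\title[Isoparametric hypersurfaces in classical groups]
{Isoparametric hypersurfaces in the\\ classical compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
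We classify the compact isoparametric hypersurfaces of $SU(N)$,
$Spin(N)$ and $Sp(N/2)$ for $N\geq20$, with no assumption on
homogeneity or on the principal curvatures. They are built explicitly
from isoparametric hypersurfaces of spheres and projective spaces,
from Clifford modules, and from complex or quaternionic structures.
Since isoparametric hypersurfaces lift from $G/K$ to $G$, the list
accounts for those of all but finitely many irreducible compact
symmetric spaces. The main tool is the action of the homology of the
loop group on the homology of the lift of the hypersurface to Hilbert
space.
\end{abstract}

\maketitle

\section{Introduction}

Terng and Thorbergsson~\cite{TT} showed that an equifocal submanifold
of a compact symmetric space lifts to an isoparametric submanifold of
a Hilbert space. In the irreducible case of codimension at least two
the lift is homogeneous~\cite{HL}, and Christ~\cite{Ch} derived from
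this the homogeneity of the submanifold itself. Gorodski and
Heintze~\cite{GH} proved that the one-parameter groups of~\cite{HL}
have everywhere defined Killing fields, a fact used in that
derivation. Together with~\cite{Ko,Ly,Wi} and the work on spaces of
rank one, these results reduce the classification of polar foliations
of irreducible compact symmetric spaces to a single case, singled out
in~\cite{DMR}: isoparametric hypersurfaces in spaces of higher rank.
There the lift has rank one and the homogeneity theorems do not apply.
Kollross~\cite{Ko} classified the homogeneous hypersurfaces and
Tang~\cite{Tg} restricted the multiplicities, but we know of no
published classification in any irreducible compact space of higher
rank. This paper gives one for the classical groups of large rank.

An example explains the method. Let $f$ be a Cartan--M\"unzner
polynomial of degree $j$ on $\R^N$. Its restriction to the complex
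null cone is a section of a line bundle over the quadric, and the norm
of this section is maximal on the Gauss image of the isoparametric
family, which is Lagrangian~\cite{Pa}. Now pull $f$ back to $Spin(N)$
by $g\mapsto ge_1$. The corresponding section lives on a product of
two quadrics and is a multiple of $f(x)\langle e_1,y\rangle^j$. The
vector $e_1$, and with it the sphere, can be read off from this
factorization. We attach such a section to every isoparametric
hypersurface of a compact simple group and show that it factors in a
similar way.

Hypersurfaces are always compact and connected. A hypersurface is
\emph{isoparametric} if its nearby parallel hypersurfaces have
constant mean curvature. A function $f$ is \emph{isoparametric} if
$\|\nabla f\|^2$ and $\Delta f$ are functions of $f$. Groups carry
bi-invariant metrics, and $e_1,e_2,\dots$ is an orthonormal basis of
the defining representation. By a \emph{structure} $J$ we mean an
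orthogonal complex structure on $\R^{2n}$ or an antilinear isometry of
$\C^{2n}$ with $J^2=-1$.

\medskip

\noindent\textbf{Theorem A.}
\textit{Let $G$ be $SU(N)$, $Spin(N)$ or $Sp(N/2)$ with $N\geq20$. Up
to translations and inversion, the isoparametric hypersurfaces of $G$
are precisely the components of the regular level sets of the
following functions of $g\in G$.
\begin{enumerate}
\item[(I)] $f(ge_1)$, where $f$ is an isoparametric function on
$\C P^{N-1}$, $S^{N-1}$ or $\HH P^{N/2-1}$, respectively.
\item[(II)] $\sum_{i=1}^k\langle J_ige_1,ge_2\rangle^2$, where
$G=Spin(N)$ and $J_1,\dots,J_k$ are anticommuting structures.
\item[(III)] $f(gJg^{-1}e_1)$, where $G=SU(2n)$ or $Spin(2n)$, $J$ is
a structure, and $f$ is an isoparametric function on the projective
space $\C P^{2n-2}$, respectively the unit sphere $S^{2n-2}$, of
$e_1^\perp$.
\item[(IV)] $\sum_{1\leq a<b\leq3}|\langle gJg^{-1}e_a,e_b\rangle|^2$,
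with $G$ and $J$ as in (III).
\end{enumerate}}

\medskip

For the classification of the functions $f$ we refer to the literature
surveyed in~\cite{DMR}. The functions in (II) are close relatives of
those in~\cite{FKM,QT}, and (IV) gives orbits of Hermann actions. Some
bound on $N$ is necessary, as Kollross' list contains further examples
in $Spin(7)$ and $Spin(16)$. We do not treat the classical groups with
$N<20$ or the exceptional groups.

With the results quoted above, Theorem~A determines the polar
foliations of these groups in every codimension. The isoparametric
hypersurfaces of a symmetric space $G/K$ are the $K$-invariant members
of the list. For two series of such spaces the determination is a step
in the proof, and we state it separately.

\medskip

\noindent\textbf{Theorem B.}
\textit{Let $n\geq10$, and view $SU(2n)/Sp(n)$ and $SO(2n)/U(n)$ as
spaces of structures $J$. An isoparametric hypersurface of either
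space is the preimage under $J\mapsto Je$, for some unit vector $e$,
of an isoparametric hypersurface of $\C P^{2n-2}$ or $S^{2n-2}$, or it
is an orbit of the connected stabilizer of a three-dimensional
subspace.}

\medskip

The proof has three steps. The unit normals of an isoparametric
hypersurface $M\subset G$ are all conjugate to one vector $\xi$, and
the first step is to find $\xi$. Rational homotopy theory, as used
in~\cite{Tg}, leaves many possibilities, because $G$ has rational
homotopy in low degrees. We use the following integral statement
instead. Let $\delta$ be the sum of the roots that are positive on
$\xi$. Let $C$ be the greatest common divisor of the numbers
$\delta(H)$, where $H$ is central in the centralizer of $\xi$ and
$\exp2\pi H=1$. The rational cohomology of the lift of $M$ to Hilbert
space has one polynomial generator~\cite{GrH}; let $2\ell$ be its
degree.

\medskip

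\noindent\textbf{Theorem C.}
\textit{Let $G$ be any compact, simple, simply connected Lie group.
Then $\ell$ is an exponent of $G$ and divides $C$. For every odd prime
$p$ not dividing $C$, there is a nonzero primitive class in
$H^{2\ell}(\Omega G;\F_p)$ which is annihilated by the Steenrod
operation $P^1$.}

\medskip

The proof rests on the fact that closed normal geodesics give classes
in $H_*(\Omega G)$ which shift the Bott--Samelson cells of the lift.
This is in the spirit of Seidel's representation~\cite{Se}, although
we need only Morse theory. Theorem~C leaves two possibilities for
$\xi$ in each group (section~\ref{sec:normal}). In the second step we
factor the section mentioned above and conclude that $M$ comes from
one of a few symmetric quotients of $G$ (section~\ref{sec:red}). In
the third step we treat these quotients
(sections~\ref{sec:grass} and~\ref{sec:str}).

\section{Preliminaries}

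Let $G$ be compact, simple and simply connected, with Lie algebra
$\Lg$ and a maximal abelian subalgebra $\Lt$. Roots and weights are
real linear forms, so that $\exp H$ acts on the weight space of $\nu$
by $e^{i\nu(H)}$. We identify $\Lt$ with $\Lt^*$ and put
$\Gamma=\{H\in\Lt\mid\exp2\pi H=1\}$.

Let $M\subset G$ be isoparametric. Then $M$ is equifocal~\cite{HLO},
and the following facts are proved in~\cite{TT}. The normal geodesics
are closed and have a common length. The parallel hypersurfaces of $M$
and two connected focal manifolds $M_\pm$, of codimensions
$m_\pm+1\geq2$, partition $G$. Each normal geodesic meets $M_+$ and
$M_-$ alternately, at a constant distance $\pi/\kappa$. These points
are its focal points and have multiplicities $m_\pm$. We put
\[ \mu=m_++m_-,\qquad F=\cos\big(\kappa\,\mathrm{dist}(\cdot,M_+)\big),
\qquad t_0=\mathrm{dist}(M,M_+), \]
and choose the labels so that $m_+\geq m_-$. The function $F$ is smooth.

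Fix a point $x_0\notin M_\pm$. Let $\hat M$ and $\hat M_+$ be the
spaces of $H^1$-paths from $x_0$ to $M$ and to $M_+$. Then $\hat M$ is
a model both for the lift of $M$ to Hilbert space and for the homotopy
fibre of $M\to G$. We need the following consequences of the tables of
Grove and Halperin~\cite[\S1]{GrH} for the homotopy fibre of a double
disc bundle.

\begin{prop}\label{grh}
The group $H_*(\hat M;\Z)$ has no odd torsion. The ring
$H^*(\hat M;\Q)$ is the tensor product of a finite dimensional algebra
and a polynomial algebra on one generator, whose degree $2\ell$ is at
most $3\mu$. If $\ell>12$, then $\mu\in\{\ell,2\ell,4\ell\}$. If in
addition $\mu=\ell$ is even, then $m_-=1$ and the normal bundle of
$M_+$ is not orientable.
\end{prop}

We next describe the spaces of structures and check the examples. Let
$\F=\R$ or $\C$, and let $\mathcal S$ be an orbit of $SO(2n)$,
respectively $SU(2n)$, in the set of structures on $\F^{2n}$. Its
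geodesics through $J$ are $e^{\theta\eta}J$, where $\eta\in\Lg$
anticommutes with $J$, and we use the metric $-\frac12\tr\eta^2$. Put
$f_{x\wedge y}(J)=\langle Jx,y\rangle$, the Hermitian product being
antilinear in its first argument, and extend linearly to
$\Lambda^2\F^{2n}$. These functions are eigenfunctions of $\Delta$
with a common eigenvalue. If $\omega$ is a decomposable unit bivector,
then
\begin{equation}\label{grad}
\|\nabla\re f_\omega\|^2=\tfrac12\big(1-\re(f_\omega^2)\big)
-\tfrac1n(\im f_\omega)^2 .
\end{equation}
To see this, view $J$ as a skew-symmetric unitary matrix. The
projection to the tangent space of the manifold of such matrices is
$X\mapsto\frac12(X-JX^*J)$, which gives the first term. For $\F=\C$
one removes in addition the component along $iJ$.

\begin{prop}\label{examples}
The functions in Theorem~A are isoparametric.
\end{prop}

\Pf In (I) we pull back by a Riemannian submersion with totally
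geodesic fibres. Up to scale the same holds in (III). Indeed, if $\pi$
is the span of $e_1$ and $Je_1$, the fibre through $J$ is a component
of the fixed point set of the reflection in $\pi$. Its normal space
consists of those $\eta$ which interchange $\pi$ and $\pi^\perp$, and
$\eta\mapsto\eta Je_1$ is a homothety from it onto $\pi^\perp$.

In (II) and (IV) the function is $h=\sum|f_a|^2$, and every linear
combination $f$ of the $f_a$ with a unit coefficient vector
satisfies~(\ref{grad}), up to a fixed scale. At a point with $h>0$,
choose $f$ with $f=\sqrt h$ there. Then $\sqrt h-\re f$ has a minimum
at that point, so $\|\nabla\sqrt h\|^2=\frac12(1-h)$. Also
by~(\ref{grad}), $\Delta|f_a|^2$ is a fixed affine function of
$|f_a|^2$. \EPf

\section{The Gauss map and the section $\Phi$}

Orient $M$ away from $M_+$. The closed geodesics of a given length
fall into finitely many conjugacy classes, so all unit normals are
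conjugate to one dominant vector $\xi\in\Lt$. The normal spheres of
$M_+$ are connected, so $-\xi$ is conjugate to $\xi$. Put
$\lambda=\kappa\xi$. Let $Z$ be the centralizer of $\xi$, with Lie
algebra $\Lz$. Let $Z'\subset Z$ be the compact connected subgroup
with Lie algebra $\Lz'=\Lz\cap\xi^\perp$, and let $\Lm=\Lz^\perp$.

The space $\Lm$ is the tangent space of the flag manifold $G/Z$, with
the K\"ahler structure defined by $\lambda$. As a complex $Z$-module
it has the weights $-\alpha$, where $\alpha$ runs over the roots with
$\alpha(\xi)>0$. We denote its complex dimension by $s$ and its
conjugate by $\bar\Lm$. Define
\[ \tilde M=\{(a,b)\in G\times G\mid ab^{-1}\in M
\mbox{ has the normal geodesic }a\exp(t\xi)b^{-1}\}. \]
The induced map $M\to G/Z\times G/Z$ is the \emph{Gauss map}.

\begin{lem}\label{frames}
$\tilde M$ is invariant under right multiplication by
$\hat Z=\{(z_1,z_2)\in Z\times Z\mid z_1z_2^{-1}\in Z'\}$. Its tangent
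space at $(a,b)$, translated to the identity, is the sum of the Lie
algebra of $\hat Z$ and a Lagrangian subspace $\Lambda=\Lambda_{a,b}$
of $\Lm\oplus\bar\Lm$.
\end{lem}

\Pf Let $S$ be the shape operator, transported to $\xi^\perp$. The
tangent space consists of the pairs $(X,Y)$ with $X-Y\perp\xi$ and
$\frac12[X+Y,\xi]=-S(X-Y)$. Hence $S$ has its image in $\Lm$, and by
symmetry it vanishes on $\Lz'$ (cf.~\cite[Lemma~4.2]{LR}). This gives
the decomposition and the invariance. The symmetry of $S$ also says
that $\langle\xi,[X,X']-[Y,Y']\rangle$ vanishes on $\Lambda$. \EPf

In particular, for $(a,b)\in\tilde M$ and $H\in\Lt$,
\begin{equation}\label{flat}
F(a\exp(H)b^{-1})=\re\zeta(H),\qquad
\zeta(H):=e^{i(\kappa t_0+\lambda(H))},
\end{equation}
so $\lambda$ is an integral weight. For $z\in Z$ let $D_z$ be the
Lagrangian subspace $\{(\Ad_zY,Y)\mid Y\in\Lm\}$. Let $\tau$ and
$\sigma$ be the antilinear reflections in $\Lambda$ and $D_1$. Let
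$E(H)$ act on both copies of the root space of $\alpha$ by
$e^{i\alpha(H)}$. The reflection in $D_{\exp H}$ is then $\sigma E(H)$.

\begin{prop}\label{det}
At every point of $\tilde M$ and for all $H\in\Lt$,
\[ \det\big(1-\tau\sigma E(H)\big)=(1-\zeta(H))^{m_+}(1+\zeta(H))^{m_-}. \]
Consequently $2\delta=\mu\lambda$.
\end{prop}

\Pf The differential of $(a,b)\mapsto a\exp(t\xi)b^{-1}$ is
$(X,Y)\mapsto\Ad_{\exp(-t\xi)}X-Y$. So the focal multiplicity at time
$t$ is $\dim(\Lambda\cap D_{\exp t\xi})$, which is the multiplicity of
the eigenvalue $1$ of the unitary operator $\tau\sigma E(t\xi)$. Since
all $\alpha(\xi)$ are positive, the eigenvalues move with nonzero
speed, and $1$ is not an eigenvalue for nonreal $t$. Hence for
$H=t\xi$ both sides have the same zeros, with the same orders. Their
quotient is entire, of exponential type and without zeros, and it
tends to $1$ as $t\to i\infty$. So it equals $1$.

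For $H=H'+t\xi$ with $H'\perp\xi$, apply this at $(a\exp H',b)$. The
last claim follows by comparing the highest frequencies. \EPf

\begin{prop}\label{coefficient}
There are a constant $F_0$ and an endomorphism $A$ of the irreducible
module $V_\lambda$ such that $F(g)=F_0+\tr(Ag)$.
\end{prop}

\Pf Up to a constant factor, the Jacobian of the projection
$\Lambda\to(\Lm\oplus\bar\Lm)/D_{\exp H}$ is the modulus of the
determinant in Proposition~\ref{det}. This has two consequences.
First, the normalized volume of each parallel hypersurface is the
image of one $\hat Z$-invariant measure on $\tilde M$. Second, the
volume density at distance $r$ from $M_+$ is proportional to
$\sin^{m_+}(\kappa r/2)\cos^{m_-}(\kappa r/2)$. Thus, for a suitable
constant $F_0$, the function $F-F_0$ is an eigenfunction of $-\Delta$
with eigenvalue $\kappa^2(1+\mu/2)=\langle\lambda,\lambda+\delta\rangle$.
This is the Casimir eigenvalue of $V_\lambda$.

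Let $\varphi\neq0$ be the component of $F-F_0$ among the coefficients
of some $V_\nu$. Averaging over the level sets of $F$ commutes with
$\Delta$, and the radial equation has only one regular solution up to
scale. So the average of $\varphi$ is a multiple of $F-F_0$. It is
nonzero since $\langle\varphi,F\rangle=\|\varphi\|^2$. Thus the mean
of $\varphi(a\exp(t\xi)b^{-1})$ over $\tilde M$ contains the frequency
$\kappa$. By the invariance of the measure, only $Z'$-fixed vectors of
$V_\nu$ contribute to this mean. Hence $\lambda$ is a weight of
$V_\nu$. As the Casimir eigenvalues agree, $\nu=\lambda$. \EPf

Let $v\in V_\lambda$ be a unit highest weight vector and define
\[ \Phi(a,b)=2\langle v,b^{-1}Aav\rangle,\qquad a,b\in G^{\C}. \]
This is a holomorphic section of a line bundle over
$G^{\C}/P\times G^{\C}/P^-$, where $P$ and $P^-$ are the opposite
parabolic subgroups defined by $\lambda$. For $a,b\in G$ it is twice
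the coefficient of $e^{i\lambda(H)}$ in $F(a\exp(H)b^{-1})$. If
$w\in G$ represents the longest element $w_0$ of the Weyl group, the
reality of $F$ gives
\begin{equation}\label{real}
\Phi^*=\Phi,\qquad\mbox{where }\Phi^*(a,b):=\overline{\Phi(aw,bw)}
\mbox{ for }a,b\in G.
\end{equation}
We identify $\Lm\oplus\bar\Lm$ with the nilradical opposite to
$P\times P^-$ and let its elements act as left invariant holomorphic
vector fields.

\begin{prop}\label{hessian}
We have $|\Phi|\leq1$ on $G\times G$, with equality on $\tilde M$. On
$\tilde M$,
\[ y\Phi=0\quad\mbox{and}\quad yy'\Phi=\langle\tau y,y'\rangle\,\Phi
\qquad\mbox{for all }y,y'\in\Lm\oplus\bar\Lm. \]
\end{prop}

\Pf The function $F(a\exp(t\xi)b^{-1})$ has its frequencies in
$[-\kappa,\kappa]$. The alternating mean of its values at the points
$t+k\pi/\kappa$, $k\in\Z$, is therefore $\re(\Phi(a,b)e^{i\kappa t})$.
So $|\Phi|\leq1$, and equality on $\tilde M$ follows
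from~(\ref{flat}).

At a maximum the first derivatives vanish. In the holomorphic
coordinate $y$, the logarithm of the squared norm of the section is
then $\re(yy\Phi/\Phi)-\|y\|^2+O(\|y\|^3)$. The quadratic part is
semidefinite and vanishes on $\Lambda$, so $\Lambda$ lies in its
kernel. This is the last identity for $y\in\Lambda$, and both sides
are complex linear in $y$. \EPf

\begin{lem}\label{anomaly}
The representation $Z'\to U(\Lm)\subset U$ induces zero on $\pi_5$,
and its image on $\pi_3$ lies in $2\pi_3(U)$.
\end{lem}

\Pf For $z\in Z'$, the subspace $D_z=(\Ad_z\oplus1)D_1$ is transversal
to a fixed $\Lambda$ by Lemma~\ref{frames}. The Lagrangian subspaces
transversal to $\Lambda$ form a contractible set, so $Z'\to U\to U/O$
is null-homotopic. Now $\pi_5(O)=0$, and $\pi_3(O)\to\pi_3(U)$ is
multiplication by~$2$. \EPf

\section{The action of the loop group}

The Hopf algebra $H_*(\Omega G;\Z)$ is commutative, torsion free and
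evenly graded~\cite{Bo}. For dominant $H\in\Gamma$ let
$X_H\subset\Omega G$ be the Schubert variety~\cite[Ch.~8]{PS}. It is
the closure of the unstable manifold, for the energy, of the conjugacy
class of the loop $\exp2\pi tH$. It is smooth along this class, and
the energy attains its maximum on $X_H$ exactly there. If $H$ is
central in $\Lz$, its complex dimension is $\delta(H)$. The
convolution of $X_H$ and $X_{H'}$ maps birationally onto $X_{H+H'}$
(see~\cite{MV}), so the fundamental classes satisfy
\begin{equation}\label{product}
\beta_H\beta_{H'}=\beta_{H+H'}.
\end{equation}

We base the loops at $x_0$. Then $\Omega G$ acts on $\hat M$ and
$\hat M_+$ by concatenation. An orbit map and the prolongation of
paths along normal geodesics give maps
$\Omega G\to\hat M\to\hat M_+$. On homology they are maps of
$H_*(\Omega G)$-modules.

\begin{lem}\label{cell}
If $H_0\in\Gamma$ is a positive multiple of $\xi$, then
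$H_{2\delta(H_0)}(\hat M_+;\Z)$ is infinite cyclic and is generated by
the image of $\beta_{H_0}$.
\end{lem}

\Pf The energy is a Morse function on $\hat M_+$. Its critical points
are the segments of the normal geodesic through $x_0$ that end on
$M_+$. Those starting towards $M_+$ have the indices $k\mu$, and the
others have the indices $k\mu+m_-$, where $k\geq0$. The index
increases strictly with the length. So $\hat M_+$ is a cell complex
with one cell in each of these dimensions.

Let $k=\lambda(H_0)$, so that $k\mu=2\delta(H_0)$. Follow each loop in
$X_{H_0}$ by the segment $c_0$ of index $0$, dividing the time in the
ratio of $2\pi\|H_0\|$ to the length of $c_0$. On the resulting cycle
the energy is at most that of the critical point $c$ of index $k\mu$.
The cycle passes through $c$ exactly once, at a smooth point. The
Hessian at $c$ is nondegenerate, and it is nonpositive on the tangent
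space of the cycle, whose dimension is the index. So this tangent
space projects isomorphically onto the negative eigenspace, and the
cycle represents the cell of dimension $k\mu$ up to sign.

Now replace $c_0$ by the $m_-$-sphere of broken geodesics which go
from $x_0$ to the nearest point of $M_-$ and from there, in any normal
direction, to $M_+$ (cf.~\cite{BS}). The same argument shows that the
cell of dimension $k\mu+m_-$ is represented by
$X_{H_0}\times S^{m_-}$ and is thus a cycle. Hence no nonzero multiple
of the first cell is a boundary. \EPf

\emph{Proof of Theorem~C}. Let $R$ be the image of $H_*(\Omega G;\Z)$
in $H_*(\hat M;\Q)$. The kernel is an ideal and a coideal, so $R$ is a
torsion free Hopf algebra. The dual of $R\otimes\Q$ is the image of
$H^*(\hat M;\Q)$ in the polynomial algebra $H^*(\Omega G;\Q)$. By
Proposition~\ref{grh} it is generated by one element of degree
$2\ell$, which is nonzero by Lemma~\ref{cell}. This element has the
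lowest positive degree in a Hopf subalgebra and is thus primitive.
Hence
\begin{equation}\label{exponent}
\pi_{2\ell}(\Omega G)\otimes\Q\to\pi_{2\ell}(\hat M)\otimes\Q
\quad\mbox{is not zero},
\end{equation}
and $\ell$ is an exponent. The Poincar\'e series of $R$ is
$1/(1-t^{2\ell})$.

Let $p$ be a prime. By Lemma~\ref{cell} and~(\ref{product}),
$\beta_{H_0}$ is not nilpotent in $R/pR$. Let $H\in\Gamma$ be dominant
and central in $\Lz$. Then $kH_0-H$ is dominant for large $k$, so
$\beta_H$ divides $\beta_{H_0}^k$ and is not nilpotent either.

By Borel's structure theorem~\cite[Theorem~7.11]{MM}, the algebra
$R/pR$ is a tensor product of polynomial algebras and of truncated
polynomial algebras whose dimensions are powers of $p$. It has at
least one polynomial generator because of $\beta_{H_0}$, and at most
one because of its Poincar\'e series. The same series shows that this
generator has degree $2\ell p^r$, where $p^r$ is the total dimension
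of the truncated part. This degree divides $\deg\beta_H=2\delta(H)$.
Every element of $\Gamma$ that is central in $\Lz$ is a difference of
two dominant ones. Hence $\ell p^r$ divides $C$.

Let $p$ be odd and prime to $C$. Then $r=0$ and $R/pR=\F_p[x]$. Since
$H_*(\hat M;\Z)$ has no $p$-torsion, the map
$H_*(\Omega G;\F_p)\to H_*(\hat M;\F_p)$ factors through $\F_p[x]$. By
Lemma~\ref{cell} it kills no power of $x$. So the image of
$H^*(\hat M;\F_p)$ in $H^*(\Omega G;\F_p)$ is dual to $\F_p[x]$, and
its primitive elements form a line in degree $2\ell$. This image is
stable under $P^1$, which preserves primitivity and raises degrees. So
$P^1$ annihilates that line. \EPf

If $M$ is invariant under right multiplication by a closed connected
subgroup $K$, then $\Omega G\to\hat M$ factors up to homotopy through
$\Omega(G/K)$. By~(\ref{exponent}),
\begin{equation}\label{quotient}
\pi_{2\ell+1}(G/K)\otimes\Q\neq0 .
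\end{equation}

\section{The normal direction}\label{sec:normal}

\emph{From now on $G$ is as in Theorem~A and
$n=\lfloor N/2\rfloor\geq10$.} In the usual coordinates put
$\varpi_q=\epsilon_1+\dots+\epsilon_q$ for $Spin(N)$ and $Sp(n)$, and
$\varpi_q=\epsilon_1+\dots+\epsilon_q-\epsilon_{N-q+1}-\dots-\epsilon_N$
for $SU(N)$.

\begin{lem}\label{steenrod}
Let $p$ be an odd prime not dividing $C$. Then $\ell+p>N$ for $SU(N)$,
and $\ell+p>n$ for the other groups.
\end{lem}

\Pf The primitive classes of $H^*(\Omega SU(N);\F_p)$ restrict
injectively to Bott's generating variety $\C P^{N-1}$~\cite{Bo}. There
$P^1t^\ell=\ell\,t^{\ell+p-1}$, and $p\nmid\ell$ because $\ell\mid C$.
So Theorem~C gives $\ell+p-1\geq N$.

For the other groups we may assume $\ell<n-1$. The primitive class
then comes from a Pontryagin class. On $BSU(n)$ this class restricts
to $\pm2c_{\ell+1}$ modulo decomposables. So the primitive class
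restricts nontrivially to $\Omega SU(n)$, and the same argument
applies. \EPf

\begin{prop}\label{direction}
We have $\lambda=j\varpi_q$, where $q\in\{1,2\}$ and $j$ is a positive
integer.
\end{prop}

\Pf In the defining representation $\C^N$ the eigenvalues of $\xi$ are
symmetric about $0$. Let $q_1,\dots,q_r$ be the multiplicities of
those with positive imaginary part, starting with the largest, and put
$p_i=q_1+\dots+q_i$. Then $Z'$ contains $SU(q_i)$. If $q_i\geq3$, the
standard representation, its dual, its exterior square and its
symmetric square induce on $\pi_5$ the multiplications by $1$, $-1$,
$q_i-4$ and $q_i+4$. Thus $\Lm$ induces, up to sign, the
multiplication by
\[ N-p_{i-1}-p_i+\varepsilon,\qquad\varepsilon=0,\ -4,\ 4\quad
\mbox{for }SU,\ Spin,\ Sp. \]
By Lemma~\ref{anomaly} this number vanishes if $q_i\geq3$. As
$p_i\leq N/2$ and $N\geq20$, we get $q_1\leq2$, and then $q_2\leq2$ if
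$r\geq2$.

Suppose $r\geq2$. The coordinates of $\delta$ on the first two blocks
differ by $q_1+q_2$. Take for $H$ the appropriate one of the vectors
$(1,-1)$, $(2,-1,-1)$, $(1,1,-2)$, $(1,1,-1,-1)$, completed by zeros.
Then $\delta(H)$ is $2$, $6$ or $8$. So $\ell$ divides $6$ or $8$, and
$5\nmid C$. For $SU(N)$, Lemma~\ref{steenrod} gives $N<13$. For the
other groups the exponents below $n-1$ are odd, so $\ell\leq3$ and
$n<8$. Both conclusions are false. \EPf

For $q=2$ we have $\delta=c\varpi_2$, where $c=N-2$, $N-3$, $N-1$ for
$SU$, $Spin$, $Sp$. We evaluate $\delta$ on the vector with the
coordinates of $\varpi_2$. Together with Proposition~\ref{det} and
Theorem~C, this gives
\begin{equation}\label{numbers}
\mu j=2c,\qquad \ell\mid4c\ \mbox{ for }SU(N),\qquad
\ell\mid2c\ \mbox{ otherwise}.
\end{equation}

\begin{prop}\label{su}
Let $G=SU(N)$ and $q=2$. Then $N$ is even and $j\leq2$. If $j=2$, then
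$(m_+,m_-)=(N-3,1)$ and the normal bundle of $M_+$ is not orientable.
\end{prop}

\Pf Under the first factor $SU(2)$ of $Z'$, the nontrivial part of
$\Lm$ consists of $N-2$ copies of $\C^2$. So $N$ is even by
Lemma~\ref{anomaly}. For $x\geq7$ the product of the odd primes up to
$x$ exceeds $3x$. Hence some odd prime $p\leq(N+4)/3$ does not divide
$N-2$, and Lemma~\ref{steenrod} gives $\ell>2(N-2)/3\geq12$. By
Proposition~\ref{grh}, $\ell$ divides $\mu$, which divides $2(N-2)$.
As $\ell\leq N-1$, we get $\ell=N-2$. The remaining claims follow
from~(\ref{numbers}) and Proposition~\ref{grh}. \EPf

\section{Reduction to symmetric quotients}\label{sec:red}

Let $I$ be the set of simple roots $\alpha$ with $\alpha(\xi)>0$. For
$Spin(N)$ and $Sp(n)$ it has one element. For $SU(N)$ it consists of
two orthogonal roots interchanged by $-w_0$. In all cases
$\lambda(\alpha^\vee)=j$ for $\alpha\in I$. Each $\alpha\in I$ gives
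two simple roots $\alpha^L$, $\alpha^R$ of $G\times G$, which we call
\emph{nodes}. For a node $x$ let $y_x\in\Lm\oplus\bar\Lm$ be a unit
root vector, chosen so that $\sigma y_{\alpha^L}=y_{\alpha^R}$.

The coordinate ring of $G^{\C}\times G^{\C}$ is factorial, and the
irreducible factors of $\Phi$ are again sections over
$G^{\C}/P\times G^{\C}/P^-$. Each has a nonnegative degree at each
node. We say that a factor \emph{involves} $x$ if its degree at $x$ is
positive. We call $x$ \emph{pure} if only one factor involves it, and
with degree one; this factor then has multiplicity $j$.
By~(\ref{real}), the operation $*$ permutes the factors, and it acts
on the nodes of each side by $-w_0$. For nodes $x\neq x'$ put
\[ \Theta_{xx}=j\,\Phi\,y_x^2\Phi-(j-1)(y_x\Phi)^2,\qquad
\Theta_{xx'}=\Phi\,y_xy_{x'}\Phi-(y_x\Phi)(y_{x'}\Phi). \]

\begin{lem}\label{factors}
$\Theta_{xx}=0$ if and only if $x$ is pure. For $x\neq x'$,
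$\Theta_{xx'}=0$ if and only if no factor involves both nodes.
\end{lem}

\Pf Let $B$ be a factor of multiplicity $k$. If $B$ does not involve
$x$, then $y_xB=0$. If it does, then $B$ does not divide $y_xB$.
Otherwise its zero set would be invariant under the minimal parabolic
subgroup of $x$, and its degree at $x$ would vanish. Modulo
$B^{2k-1}$, and up to a factor prime to $B$,
\[ \Theta_{xx}\equiv k(k-j)B^{2k-2}(y_xB)^2,\qquad
\Theta_{xx'}\equiv-kB^{2k-2}(y_xB)(y_{x'}B). \]
This proves the two implications from left to right. The converses
follow by differentiating $\log\Phi$, since $y_x$ and $y_{x'}$ commute
and $y_x^2B=0$ if $B$ has degree one at $x$. \EPf

\begin{lem}\label{hirota}
Let $\alpha\in I$. Then $\Theta_{\alpha^L\alpha^R}=0$ and
$\Theta_{\alpha^L\alpha^L}\Theta_{\alpha^R\alpha^R}=0$. If
$I=\{\alpha,\beta\}$, then
\[ \Theta_{\alpha^L\beta^L}\Theta_{\alpha^R\beta^R}
+\Theta_{\alpha^L\beta^R}\Theta_{\alpha^R\beta^L}=0, \]
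and the $4\times4$ matrix $(y_xy_{x'}\Phi)$ is singular on $\tilde M$.
\end{lem}

\Pf On $\tilde M$ put $u_{xx'}=y_xy_{x'}\Phi/\Phi$. By
Proposition~\ref{hessian}, the block of $\tau\sigma$ belonging to the
nodes is the matrix $\bar u$ with the columns $L$ and $R$
interchanged. No nonzero multiple of $\lambda$ lies in the span of
$I$. So in Proposition~\ref{det} the coefficients of the frequencies
$\alpha$, $2\alpha$, $\alpha+\beta$ and $2\alpha+2\beta$ vanish. They
depend only on that block. They give, in this order, the four
assertions with $u$ in place of $\Theta$. On $\tilde M$ we have
$\Theta_{xx}=j\Phi^2u_{xx}$ and $\Theta_{xx'}=\Phi^2u_{xx'}$, so the
three equations hold there.

By the usual $\mathfrak{sl}_2$ relations, each $\Theta$ is annihilated
by the positive root vectors. So the left hand sides are holomorphic
sections over the full flag manifold of $G\times G$. By
Lemma~\ref{frames}, the tangent spaces of the image of $\tilde M$ span
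those of the flag manifold over $\C$. Hence these sections vanish
identically. \EPf

\begin{prop}\label{split}
We have $\Phi(a,b)=\Phi_1(a)\Phi_2(b)$. After possibly replacing $M$
by $M^{-1}$, we have $\Phi_2=B^j$ for $Spin(N)$ and $Sp(n)$, and
$\Phi_2=(BB^*)^j$ for $SU(N)$. Here $B$ is given by a vector in the
$q$-th fundamental representation, and in the first case $B^*$ is a
multiple of $B$.
\end{prop}

\Pf By the two lemmas, no factor involves both $\alpha^L$ and
$\alpha^R$, and one of these nodes is pure. Inversion interchanges the
two sides, so we may assume that $\alpha^R$ is pure. Let $B$ be its
factor. If $I=\{\alpha\}$ we are done.

Let $I=\{\alpha,\beta\}$. Then $\beta^R$ is pure too, with factor
$B^*$. If $B$ involves only $\alpha^R$, we are done. If $B$ involves
$\beta^L$, then $\Phi$ is a multiple of $(BB^*)^j$. Then
$\Theta_{\alpha^L\beta^L}=0$, whereas $\Theta_{\alpha^R\beta^L}$ and
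$\Theta_{\alpha^L\beta^R}$ are nonzero. This contradicts
Lemma~\ref{hirota}.

Finally let $B$ involve $\beta^R$. Then $\Phi=\Phi_1(a)B(b)^j$ and
$\Theta_{\alpha^R\beta^R}\neq0$, so $\Theta_{\alpha^L\beta^L}=0$. The
$4\times4$ determinant is now
$-u_{\alpha^L\alpha^L}u_{\beta^L\beta^L}u_{\alpha^R\beta^R}^2$. Its
vanishing gives, as before,
$\Theta_{\alpha^L\alpha^L}\Theta_{\beta^L\beta^L}=0$. So $\alpha^L$
and $\beta^L$ are pure and have distinct factors. Inversion brings us
back to the first case. \EPf

Since $\Phi$ is a product, Proposition~\ref{hessian} shows that
$\Lambda$ is the sum of Lagrangian subspaces of $\Lm$ and $\bar\Lm$.
Therefore
\begin{equation}\label{rank}
\mbox{both components of the Gauss map have rank $s$.}
\end{equation}
In particular, $|\Phi_2|$ attains its maximum on a subset $L$ of $G/Z$
of dimension at least $s$. This determines $B$.

\begin{prop}\label{descent}
After possibly replacing $M$ by $M^{-1}$, the function $F$ descends to
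one of the following spaces $G/K$.
\begin{enumerate}
\item[(i)] $\C P^{N-1}$, $S^{N-1}$ or $\HH P^{n-1}$.
\item[(ii)] $G_k(\HH^n)$ with $2\leq k\leq n/2$, or the Grassmannian
$G_2^+(\R^N)$ of oriented planes, or $G_2(\C^N)$.
\item[(iii)] $SU(2n)/Sp(n)$ or $SO(2n)/U(n)$.
\end{enumerate}
In (ii) and (iii) we have $q=2$.
\end{prop}

\Pf As $\Phi$ determines $A$, the function $F$ is right invariant
under the connected stabilizer $K$ of $\Phi_2$. For $Spin(N)$ and
$Sp(n)$ the operation $*$ is the real or quaternionic structure of the
fundamental representation. So this representation is real, and we may
take $B$ real. For $q=1$ this excludes $Sp(n)$, and the other two
groups give (i). Let $q=2$.

\emph{The case $Spin(N)$.} Here $B\in\mathfrak{so}(N)$, with normal
form $b_1\geq\dots\geq b_n\geq0$ under $O(N)$, and $s=2(N-4)+1$. The
highest weight vectors of a fixed norm are the $x+iy$ with $x$
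conjugate to the highest root $\theta$ and $y$ in a circle determined
by $x$. So $L$ is a circle bundle over the set of those $x$ that
maximize $\langle B,x\rangle$. That set is the orbit of $\theta$ under
the centralizer of $B$. The roots $\alpha\neq\theta$ with
$\langle\alpha,\theta\rangle>0$ form $N-4$ pairs with sum $\theta$,
and the dimension of the orbit is twice the number of these roots that
vanish on $B$. At most one root in each pair does, so $\dim L\geq s$
forces one in each pair to vanish. The pairs are
$\{\epsilon_1\mp\epsilon_i,\epsilon_2\pm\epsilon_i\}$ for $i\geq3$,
and $\{\epsilon_1,\epsilon_2\}$ if $N$ is odd. Hence either $b_2=0$,
or $N$ is even and all $b_i$ are equal.

\emph{The case $Sp(n)$.} Here $B$ is a traceless quaternionic
Hermitian matrix and $s=4n-5$. Now $x$ is conjugate to
$\mathrm{diag}(1,0,\dots,0,-1)$ and $y$ runs through a $3$-sphere. If
the extreme eigenvalues of $B$ have multiplicities $k$ and $k'$, then
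$\dim L=4(k+k'-2)+3$. Hence $k+k'=n$.

\emph{The case $SU(N)$.} Here $B\in\Lambda^2\C^N$, with singular
values $b_1\geq\dots\geq b_n\geq0$, and $s=4N-12$. We must maximize
$|\langle B,x\rangle\langle B,y\rangle|$ over decomposable unit
bivectors $x$, $y$ with orthogonal planes. Suppose that $b_1$ has
multiplicity $k\geq2$. Then $L$ is the manifold of pairs of orthogonal
lines in $\HH^k$, of dimension $8k-12$, so $k=n$. Suppose instead that
$b_1>b_2>0$ and that $b_2$ has multiplicity $k$. We have
$|\langle B,x\rangle|+|\langle B,y\rangle|\leq b_1+b_2$, and at a
maximum both summands equal $(b_1+b_2)/2$. With suitable phases, $x+y$
then runs through an $\HH P^{k-1}$, and its admissible decompositions
form a $3$-sphere. So $\dim L=4k-1<s$. Thus either all $b_i$ are equal
or $b_2=0$.

In each case the stabilizer is one of those listed. \EPf

Case (i) gives the functions (I). In the other cases we pass to $G/K$
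and keep the notation $F$, $M_\pm$. A normal vector at $x\in G/K$ is
the value of a unique transvection $\eta\in\Lg$, a multiple of
$\Ad_a\xi$. Put $Z'_\eta=aZ'a^{-1}$. By Lemma~\ref{frames},
\begin{equation}\label{leaf}
\mbox{$Z'_\eta\cdot x$ lies in the level set of $x$, and $\eta$ is
normal along it.}
\end{equation}
This holds also for $x\in M_\pm$.

\section{Grassmannians}\label{sec:grass}

\begin{prop}\label{quaternionic}
In the case $G_k(\HH^n)$ with $2\leq k\leq n/2$, the function $F$ is
invariant under a conjugate of $Sp(1)\times Sp(n-1)$. So $M^{-1}$ is
of type (I).
\end{prop}

\Pf By~(\ref{quotient}), $\ell\geq2(n-k)+1\geq11$. So $\mu\geq8$ and
$m_+\geq4$. At $V\in M_+$ the normal space is a real subspace of
$\mathrm{Hom}_{\HH}(V,V^\perp)$ of dimension at least $5$, and its
nonzero elements have rank one because $q=2$. They must have a common
kernel or a common image, and by the dimension they cannot have both.
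The same alternative holds on all of $M_+$. Replacing $V$ by $V^\perp$
if necessary, we assume that they have a common kernel. Let
$v(V)\subset V$ be the line orthogonal to it.

If a normal vector at $V$ has the image $w$, then by~(\ref{leaf})
every $V'$ with $v(V)\subset V'\subset w^\perp$ lies in $M_+$ and has
$v(V')=v(V)$. At least two different lines $w$ occur. So the tangent
spaces of these submanifolds span that of
$\{V'\mid V'\supset v(V)\}$. The latter tangent spaces thus form a
smooth distribution on $M_+$ along which $v$ is constant. Each fibre
of $v$ is therefore open and closed in the corresponding
sub-Grassmannian, and equal to it. Any two lines lie in a common $V$,
so $v$ is constant and $M_+=\{V\mid V\supset v\}$. \EPf

On $G_2^+(\R^N)$ and $G_2(\C^N)$, the condition $q=2$ says that the
gradient of $F$ at $V$ is a multiple of an isometry $V\to V^\perp$.
Fix a unit vector $x$, and put $F_x(y)=F(x\wedge y)$ for unit vectors
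$y\perp x$. Then $\|\nabla F_x\|^2$ is a fixed positive multiple of
$1-F_x^2$. In particular, the only critical values of $F_x$ are $\pm1$.

\begin{prop}\label{quadric}
In the case $G_2^+(\R^N)$, the hypersurface is of type (II).
\end{prop}

\Pf By~(\ref{quotient}), $\ell=N-2$ for odd $N$, and
$\ell\in\{n-1,N-3\}$ for even $N$. As $\ell\mid2(N-3)$, we have
$\ell=N-3$. So $j\leq2$ by Proposition~\ref{grh} and~(\ref{numbers}).
By Proposition~\ref{coefficient}, $F-F_0$ is a homogeneous polynomial
of degree $j$ in $x\wedge y$.

If $j=1$, then $F=\langle Jx,y\rangle$ with $J$ skew-symmetric. The
maximum $\|Jx\|$ of $F_x$ is $1$, so $J$ is a structure.

If $j=2$, then $F$ is the sectional curvature of an algebraic
curvature tensor. Its Jacobi operators on $x^\perp$ have only the
eigenvalues $\pm1$, with constant multiplicities by continuity. So the
tensor is Osserman. Nikolayevsky~\cite{Ni} proved that every Osserman
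algebraic curvature tensor in dimension $N\neq8,16$ has a Clifford
structure. This means that its sectional curvature is
$c_0+\sum(c_i-c_0)\langle J_ix,y\rangle^2$, where the $J_i$ are
anticommuting structures and $c_0$ and the $c_i\neq c_0$ are the
eigenvalues. Hence $\pm F=1-2\sum\langle J_ix,y\rangle^2$. \EPf

\begin{prop}\label{complex}
In the case $G_2(\C^N)$, we have $F=1-2|\langle Jx,y\rangle|^2$ for a
structure $J$. So $M^{-1}$ is of type (III).
\end{prop}

\Pf We use Proposition~\ref{su}. Suppose $j=2$. The manifolds $M_\pm$
meet $P(x^\perp)$ transversally. So the level sets of $F_x$ in
$S^{2N-3}$ are tubes about two submanifolds of codimensions $N-2$ and
$2$ at distance $\pi/4$. They form an isoparametric family with four
principal curvatures, one of them simple. By Takagi's
theorem~\cite{Ta} it is the orbit foliation of $SO(2)\times SO(N-1)$
on $\R^2\otimes\R^{N-1}$, and this is its connected symmetry group.
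The Hopf circle lies in this group. It is the factor $SO(2)$ because
$N-1$ is odd. Hence $M_-\cap P(x^\perp)$ is a smooth complex quadric
for every $x$. Its defining forms make up a line bundle $\mathcal L$
over $\C P^{N-1}$ with $x^\perp\otimes\mathcal L\cong(x^\perp)^*$.
Taking first Chern classes gives $N-1\mid2$, which is false.

So $j=1$, and $F$ is a Hermitian form in $x\wedge y$. The eigenspaces
of the forms $F_x$ split the bundle $x^\perp$, which is a twist of the
tangent bundle of $\C P^{N-1}$. By Glover, Homer and Stong~\cite{GHS},
in any such splitting one summand is a line bundle. As $m_-\leq m_+$,
it is the eigenbundle of $-1$.

The Hermitian form $\frac12(\|x\wedge y\|^2-F(x\wedge y))$ in $y$ thus
has rank one, and its entries have bidegree $(1,1)$ in $x$. By unique
factorization its matrix is a scalar polynomial times $u(x)u(x)^*$,
where $u$ is constant, linear or antilinear. Since $u(x)\perp x$, the
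map $u$ is antilinear and skew. The scalar is then a constant, which
we absorb in $u$. Then $\|u(x)\|=\|x\|$, so $u$ is a structure. \EPf

\section{Spaces of structures}\label{sec:str}

We now prove Theorem~B. Let $G/K=\mathcal S$ and $N=2n$. A structure
$J$ makes $\F^{2n}$ an $n$-dimensional space over $\K=\C$ if $\F=\R$,
and over $\K=\HH$ if $\F=\C$. The eigenvalues of a transvection have
even multiplicities, so $q=2$. We call a normal vector $\eta$
\emph{normalized} if $-\eta^2$ is the projection onto a $\K$-plane
$\Pi_\eta$.

We have $j\leq2$. For $\F=\C$ this is Proposition~\ref{su}. For
$\F=\R$, (\ref{quotient}) shows that $\ell$ is odd and at least $n-1$.
So $\ell=2n-3$ by~(\ref{numbers}), and Proposition~\ref{grh} applies.
Hence the normal spaces of $M_+$ have dimension at least $10$ for
$\F=\R$, and at least $18$ for $\F=\C$.

\begin{lem}\label{line}
For $J\in M_+$ there is a unique $\K$-line $\pi(J)$ contained in all
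$\Pi_\eta$. Every normal vector at $J$ interchanges $\pi(J)$ and a
subspace of $\pi(J)^\perp$. The orbit of $J$ under the connected
stabilizer of $\pi(J)$ lies in $M_+$, and $\pi$ is constant on it.
\end{lem}

\Pf Any two of the planes $\Pi_\eta$ meet, for otherwise a sum of two
normal vectors would have $\K$-rank four. So they contain a common
line or lie in a common $\K^3$. In the second case the normal space
would have dimension at most $6$, respectively $14$. So there is a
common line $\pi$, and it is unique for the same reason.

For $\F=\R$, the map $\eta$ is skew and $J$-antilinear, so it
interchanges $\pi$ and the line $w_\eta=\Pi_\eta\ominus\pi$. For
$\F=\C$, the compression of $i\eta$ to $\pi^\perp$ is Hermitian, has
rank at most one, and is linear in $\eta$. If it is not identically
zero, it is a multiple of a fixed projection. Then $\Pi_\eta$ is the
same for generic $\eta$, which is impossible. So it is zero, and as
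$\eta$ is traceless, $\eta$ again interchanges $\pi$ and $w_\eta$.

By the dimension of the normal space, four of the lines $w_\eta$, say
$w_1,\dots,w_4$, are independent. By~(\ref{leaf}), $\pi$ stays inside
$\Pi_\eta$ along $Z'_\eta\cdot J$. So the derivative of $\pi$ along
this orbit takes its values in $\mathrm{Hom}(\pi,w_\eta)$. A
transvection supported on $(\pi+w_a+w_b)^\perp$, $a\neq b$, is tangent
to two of these orbits and thus lies in the kernel of $d\pi$.

Such transvections span all transvections supported on $\pi^\perp$.
Indeed, a skew or Hermitian form orthogonal to them vanishes on each
$(\pi+w_a+w_b)^\perp$, after we subtract a scalar in the Hermitian
case. Extend $w_1,\dots,w_4$ to a basis of $\pi^\perp$. Any two
vectors of the dual basis lie in one of these subspaces, so the form
is zero.

For $\F=\C$ the orbit in the statement has one more direction. It is
given by the element $Y_\eta$ of the Lie algebra of $Z'_\eta$ which
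equals $i$ on $\Pi_\eta$ and is scalar on $\Pi_\eta^\perp$. The
differences $Y_\eta-Y_{\eta'}$ are supported on $\pi^\perp$. So
$d\pi(Y_\eta)$ is independent of $\eta$, and is therefore zero.

The tangent spaces of the orbits thus form a smooth distribution on
$M_+$ along which $\pi$ is constant. We conclude as in
Proposition~\ref{quaternionic}. \EPf

For $J\in M_+$ let $\omega(J)$ be the unit bivector of the plane
$\pi(J)$ with $f_{\omega(J)}(J)=1$. By Lemma~\ref{line}, the map
$\omega$ fibres $M_+$ over a compact connected manifold $X$ of
decomposable unit bivectors, and its fibres are the sets
$\{f_\omega=1\}$. For $\F=\C$, the manifold $X$ is invariant under
$U(1)$. Counting dimensions gives
\begin{equation}\label{dimX}
\dim X=N-3-m_+\quad(\F=\R),\qquad\dim X=2N-4-m_+\quad(\F=\C).
\end{equation}
Along $e^{\theta\eta}J$, with $J\in M_+$ and $\eta$ normalized, we
have $f_{\omega(J)}=\cos\theta$ and $F=\cos k\theta$. Here $k=j$ for
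$\F=\R$ and $k=2j$ for $\F=\C$. By~(\ref{grad}), the distance to an
orbit as in Lemma~\ref{line} is $\sqrt2\arccos f_\omega$ for $\F=\R$
and $\sqrt2\arccos|f_\omega|$ for $\F=\C$. Hence
\begin{equation}\label{support}
F=\cos k\theta,\qquad\mbox{where}\quad
\cos\theta=\max_{\omega\in X}\re f_\omega .
\end{equation}
We have to consider $k=1$, $2$ and $4$.

\begin{lem}\label{linear}
If $k=1$, then $X$ is a point. If $k=2$, then $X$ is the unit sphere
of a linear space of decomposable bivectors.
\end{lem}

\Pf If $k=1$, then $m_+\geq\mu/2=N-3$, and~(\ref{dimX}) applies.

Let $k=2$. Then $\dim X=m_-$. Fix $J\in M_-$. The geodesic with unit
normal direction $\eta$ at $J$ reaches $M_+$ at $\theta=\pi/2$, in the
fibre over some $\omega_\eta\in X$. Then $f_{\omega_\eta}(J)=0$, and
by~(\ref{grad}) the gradient of $\re f_{\omega_\eta}$ at $J$ is a fixed
multiple of $\eta$. So $\eta\mapsto\omega_\eta$ is a continuous
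injection $S^{m_-}\to X$, and it is onto by invariance of domain. Let
$W$ be the real span of $X$; for $\F=\C$ it is a complex subspace. We
have shown that $f_w$ vanishes on $M_-$ for all $w\in W$, and that
$w\mapsto\nabla\re f_w$ maps $W$ onto the normal space at $J$.

We claim that this map is injective. If $w$ is in its kernel, then
$f_w(J)=0$ and $J$ is a critical point of $\re f_w$. So $w$
corresponds to $YJ$, where $Y$ is self-adjoint and commutes with $J$.
The Hessian of $\re f_w$ is a multiple of $\eta\mapsto\tr(Y\eta^2)$,
and it vanishes on $T_JM_-$. Let $y_1,\dots,y_n$ be the eigenvalues of
$Y$ over $\K$. On the transvections that interchange the eigenlines
$a$ and $b$, the Hessian is proportional to $y_a+y_b$.

Suppose $Y\neq0$. Changing its sign if necessary, we may assume that
$\|Y\|$ occurs $r\geq1$ times as an eigenvalue and $-\|Y\|$ occurs
$r'\leq r$ times. Then at least $\binom r2+r(n-r-r')\geq n-2$ of the
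sums $y_a+y_b$, $a<b$, are positive. So the Hessian is definite on a
subspace of dimension $(n-2)\dim_\R\K$. This exceeds $\mu/2+1$, and
hence the codimension of $M_-$, which is a contradiction.

So $\dim W=m_-+1$, and $X$ is the whole unit sphere of $W$. \EPf

\begin{lem}\label{quartic}
If $k=4$, then the planes $\pi(J)$ have a common complex line.
\end{lem}

\Pf Here $\F=\C$ and $j=2$, so $m_+=N-3$. The planes $\pi(J)$ form a
connected manifold $\bar X=X/U(1)$ of dimension $N-2$. Let
$\mathcal U$ be the connected manifold of pairs $(J,\eta)$, where
$J\in M_+$ and $\eta$ is a normalized normal vector. By
Proposition~\ref{coefficient}, all sets below are semialgebraic and
all maps are analytic. The point $J'=e^{\pi\eta/2}J$ lies in $M_+$,
and $(J,\eta)\mapsto(J',-\eta)$ is an involution of $\mathcal U$. The
planes $\pi=\pi(J)$ and $\pi'=\pi(J')$ lie in $\Pi_\eta\cong\C^4$.
They are distinct, because $J'=\eta J$ on $\Pi_\eta$ does not preserve
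$\pi$. By~(\ref{rank}), the map $(J,\eta)\mapsto\eta$ has rank
$4N-12$.

\emph{Step 1: $\pi\cap\pi'$ is a line.} Otherwise
$\Pi_\eta=\pi+\pi'$ on an open set. There $\eta$ depends on at most
$2(N-2)+8<4N-12$ real parameters.

\emph{Step 2: this line $e$ depends only on $\pi$.} The map $\eta$
interchanges each of $\pi$ and $\pi'$ with its complement in
$\Pi_\eta$. So for given $\pi$ and $\pi'$, it is determined by
$\Pi_\eta\supset\pi+\pi'$ and two phases, that is, by $2N-6$
parameters. Hence the map $\mathcal U\to\bar X\times\bar X$ has
generic rank at least $2N-6$. Generically, then, $\pi$ can be moved in
$N-4$ independent directions with $\pi'$ fixed. Such a direction,
viewed in $\mathrm{Hom}(\pi,\C^N/\pi)$, maps $e$ into the complex line
$(\pi+\pi')/\pi$. So the vectors of $T_\pi\bar X$ that annihilate $e$
form a subspace of dimension at least $N-6$. By continuity this holds
on all of $\mathcal U$. Since $2(N-6)>N-2$, no second line in $\pi$
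has this property. We obtain a map $e:\bar X\to\C P^{N-1}$, and by the
involution, $e(\pi')=e(\pi)$.

\emph{Step 3: $e$ is constant.} Use the same letter for a unit vector
in $e(\pi)$. As $\pi'$ is $J'$-invariant, it is spanned by $e$ and
$\eta Je$. The vectors $\eta Je$, with $\eta$ normal at $J$, form a
real subspace $W_J$ of $\pi^\perp$ of dimension $N-2$. View the fibre
$Y$ of the map $e$ through $\pi$ as a subset of $P(e^\perp)$. By
Step~2 it contains the image $[W_J]$ of $W_J\setminus\{0\}$, and
likewise every $[W_{J'}]$.

If all $W_J$ were complex subspaces, the normal bundle of $M_+$ would
be orientable, contrary to Proposition~\ref{su}. So we can choose
$(J,\eta)$ such that neither $W_J$ nor $W_{J'}$ is complex, and this
persists for nearby $\eta$. Then $[W_{J'}]$ has dimension $N-3$, and
the complex spans of $W_J$ and $W_{J'}$ have dimension at least $N/2$.

Suppose that $e$ is not constant. Then $\dim Y\leq N-3$, so $[W_{J'}]$
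contains an open subset of one of the finitely many connected analytic
strata of $Y$ of that dimension. The complex span of $W_{J'}$ is the
span of this stratum. It is therefore a fixed subspace $U$ for all
$\eta$ in an open subset of the normal sphere at $J$. But
$W_{J'}\perp\pi'$, so $U$ is orthogonal to $\eta Je$ for these $\eta$,
and hence to $W_J$. This gives two orthogonal subspaces of dimension
at least $N/2$ in $e^\perp\cong\C^{N-1}$, a contradiction. \EPf

\emph{Proof of Theorem~B}. A linear space of decomposable bivectors is
contained in $e\wedge\F^N$ for some unit vector $e$, or it equals
$\Lambda^2U$ for a three-dimensional subspace $U$. So by
Lemmas~\ref{linear} and~\ref{quartic}, either $X\subset e\wedge\F^N$
or $X$ is the unit sphere of $\Lambda^2U$.

In the first case~(\ref{support}) shows that $F$ factors through
$J\mapsto Je$. This is a Riemannian submersion with totally geodesic
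fibres, up to scale, so the induced function is isoparametric.

In the second case $\frac12(1+F)$ is the function (IV) for an
orthonormal basis of $U$. It is invariant under the connected
stabilizer of $U$, which acts with cohomogeneity one~\cite{Ko}. \EPf

\emph{Proof of Theorem~A}. The listed functions are isoparametric by
Proposition~\ref{examples}. Conversely, apply
Proposition~\ref{descent} to a given hypersurface. Its case (i) gives
(I). Its case (ii) gives (I), (II) or (III) by
Propositions~\ref{quaternionic}, \ref{quadric} and~\ref{complex}. Its
case (iii) gives (III) or (IV) by the preceding proof. \EPf

\end{document}
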